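\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{theoremalph}{Theorem}
\renewcommand{\thetheoremalph}{\Alph{theoremalph}}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Tits alternative fails for free actions]{Tits alternative fails for free actions on finite-dimensional CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a finitely generated simple group, all of whose non-trivial proper subgroups are infinite cyclic, that acts freely and properly on a proper $3$-dimensional $\CAT(0)$ space. The same group acts freely, properly, and by hyperbolic isometries on a complete $2$-dimensional $\CAT(0)$ space. Thus the Tits alternative, which holds for free actions on finite-dimensional $\CAT(0)$ cube complexes and on $\CAT(0)$ triangle complexes, is not a consequence of non-positive curvature and finite dimension.
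\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Tits \cite{Tits}, a finitely generated linear group is virtually soluble unless it contains a non-abelian free group. A group whose finitely generated subgroups all obey this dichotomy is said to satisfy the \emph{Tits alternative}. The alternative is expected of groups acting properly and cocompactly on $\CAT(0)$ spaces \cite[Quest~2.8]{Bes}. Since a subgroup inherits the action but not its cocompactness, one is led to study proper actions with a bound on the order of the stabilisers, and first of all free ones.

For several classes of spaces this information is enough. Sageev--Wise proved the alternative for such actions on finite-dimensional $\CAT(0)$ cube complexes \cite{SW}. Martin--Przytycki allowed infinite cube stabilisers, under a local condition, and deduced the alternative for Artin groups of type FC \cite{MP}. Osajda--Przytycki, following work of Ballmann--Brin \cite{BB}, treated $\CAT(0)$ triangle complexes \cite{OP}, and Ji--Wu treated visibility spaces with bounded packing \cite{JW}. The standard counterexamples need either infinite dimension, like Thompson's group $F$ \cite{Far}, or unbounded finite subgroups, like $A_5\wr\mathbb Z$ (see \cite[\S2]{MP}). Moreover, many natural candidates cannot act on any complete finite-dimensional $\CAT(0)$ space without a global fixed point. Extending \cite{NOP,IK}, Hou--Izeki--Ji--Karlsson--Wu proved this for finitely generated groups that have bounded exponent, or are amenable and simple \cite{HIJKW}.

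This raises the question whether the Tits alternative holds for every group acting freely and properly on a finite-dimensional $\CAT(0)$ space. We show that it does not. By a \emph{Tarski monster} we mean a non-abelian simple group all of whose non-trivial proper subgroups are infinite cyclic. Such a group is torsion-free and $2$-generated, has no non-abelian free subgroup, and is not virtually soluble. The first examples are due to Olshanskii \cite{Ol79}. All actions below are by isometries, and an action is \emph{proper} if for each point $x$ and each $R$ only finitely many elements move $x$ by at most $R$.

\begin{theoremalph}\label{thm:A}
There is a Tarski monster $G$ acting freely and properly on a proper $\CAT(0)$ space $Y$ that is equivariantly homeomorphic to a locally finite $3$-dimensional simplicial complex. Each non-trivial element of $G$ moves each point of $Y$ by at least~$1$.
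\end{theoremalph}

The hypotheses on stabilisers in \cite{SW} and \cite{MP} hold trivially for free actions. So in these results one cannot replace the cube complex by a locally finite, finite-dimensional complex with an arbitrary $\CAT(0)$ metric.

If we do not insist on local compactness, we can lower the dimension and make the action semisimple. For general $\CAT(0)$ spaces, dimension means geometric dimension in the sense of \cite{Kle}.

\begin{theoremalph}\label{thm:B}
The group $G$ of Theorem~\ref{thm:A} also acts freely and properly on a complete separable $2$-dimensional $\CAT(0)$ space $X$, without a global fixed point in $\partial X$. Each non-trivial element acts as a hyperbolic isometry of translation length at least~$1$. The group $G$ is not amenable.
\end{theoremalph}

Hence the theorem of \cite{OP} does not extend from complexes to spaces. The dimension is the least possible, since a $1$-dimensional $\CAT(0)$ space is an $\R$-tree. We obtain $G$ as a quotient of any given non-cyclic fundamental group of a finite, piecewise hyperbolic, locally $\CAT(-1)$ complex of dimension at most $2$ (Theorem~\ref{thm:general}).

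These results leave open the Tits alternative for cocompact actions, for complexes with finitely many shapes, and for Riemannian manifolds. We do not claim that the action on $Y$ is semisimple, or that $X$ is proper.

As in \cite{Ol93}, the group $G$ is a limit of hyperbolic groups, in which each new relation forces a given element into a given non-cyclic subgroup. We realise each relation by gluing a disc to a compact negatively curved $2$-complex. The idea of filling closed geodesics by large, nearly flat discs, and of folding the discs together where their boundaries overlap, goes back to Gromov \cite{Gro}. It was worked out for small cancellation over graphs of groups by Martin \cite{Mar}, and with $\CAT(-1)$ metrics for classical small cancellation by Brown \cite{Bro}.

To iterate, we must leave the metric almost unchanged, although the boundary of each disc has to turn by at least $2\pi$. In the absence of torsion, this angle cannot be spread over many periods of a short geodesic. Instead, we create a single weak cone point, and let a long relator pass through it many times. The space $X$ is a limit of the universal covers of the resulting complexes, and $Y$ is the universal cover of their mapping telescope.

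\section{A gluing criterion}

We use freely Reshetnyak's gluing theorem, the Cartan--Hadamard theorem, the link condition for $2$-complexes, and the four-point condition \cite[II.11.1, II.4.1, II.5.6, II.1.11]{BH}. Our discs will be attached along subsets that are not convex, in spaces that are not polyhedral. This section provides the link condition needed for that.

Let $v$ be a point of a locally $\CAT(0)$ space. For directions $u,u'$ at $v$, put
$$\angle^*(u,u')=\inf\sum_{i=1}^{n}\angle(u_{i-1},u_i)\in[0,\infty],$$
where the infimum is over all sequences of directions $u=u_0,\ldots,u_n=u'$ with $\angle(u_{i-1},u_i)<\pi$. Then $\angle^*$ satisfies the triangle inequality, and $\angle^*\geq\angle$, with equality when $\angle<\pi$. Passing to a locally convex subspace can only increase $\angle^*$.

\begin{lem}\label{lem:glue}
Let $\kappa\geq0$, and let $B$ be the closed ball of radius $\rho$ about a point $v$ of a complete $\CAT(-\kappa)$ space. Let $\Lambda$ be a finite metric graph, and let $C$ be the cone of radius $\rho$ over $\Lambda$, made of sectors of constant curvature at most $-\kappa$. Let $V$ be a set of valence one vertices of $\Lambda$. Form $Z$ by identifying the radii of $C$ over $V$ with radii of $B$ that pairwise meet only at $v$. Suppose that each embedded cycle of $\Lambda$ has length at least $2\pi$, and that the following holds.
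\begin{description}
\item[$(*)$] If $P_1,\ldots,P_k$ are non-trivial reduced edge-paths in $\Lambda$, with $P_i$ going from $u_i\in V$ to $u_i'\in V$, and $u_i'\neq u_{i+1}$ for all $i$ modulo $k$, then
$$\sum_{i=1}^k\big(|P_i|+\angle^*(u_i',u_{i+1})\big)\geq2\pi,$$
where $\angle^*$ is computed in $B$.
\end{description}
Then $Z$ is $\CAT(-\kappa)$.
\end{lem}

\begin{proof}
Subdivide $\Lambda$ into edges of length less than $\pi$. Call $B$ and the sectors over these edges the \emph{pieces}. Each piece is $\CAT(-\kappa)$. A \emph{polygon} is a closed path made of finitely many \emph{sides}, each a geodesic in a piece.

We claim that each polygon has a length-preserving lift to a closed path in a $\CAT(-\kappa)$ space $W$ equipped with a $1$-Lipschitz map $W\to Z$. The claim implies the lemma. Indeed, given four points of $Z$, apply it to polygons through them that realise the four consecutive distances up to an error tending to $0$. The two diagonals are at least as long in $W$ as in $Z$. So in the limit we get the four-point condition in the complete length space $Z$.

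To prove the claim, consider for each side the triangle that it spans with $v$. By Reshetnyak's majorisation theorem \cite{Res}, the solid comparison triangle of curvature $-\kappa$ has a $1$-Lipschitz map to the piece, extending the comparison map on the boundary. Glue these solid triangles cyclically along their radial sides, and call the result $W$.

If the polygon passes through $v$, we may take $v$ to be one of its vertices. Then $W$ is built by successive gluings along segments and points, and so it is $\CAT(-\kappa)$. Otherwise, $W$ is contractible and locally $\CAT(-\kappa)$ away from its apex, and it is a cone near the apex. If the cone angle is at least $2\pi$, then $W$ is again $\CAT(-\kappa)$.

In the remaining case, the angles at $v$ subtended by the sides, measured in the pieces, have sum less than $2\pi$. Let $\Gamma$ be obtained from $\Lambda$ by identifying $V$ to one vertex. Map $Z\setminus\{v\}$ to $\Gamma$ by projecting $C\setminus\{v\}$ radially and sending $B\setminus\{v\}$ to that vertex. Define the weight of a closed path in $\Gamma$ to be its length, increased by $\angle^*(u',u)$ each time it arrives at that vertex through $u'\in V$ and leaves through $u\in V$. The image of the polygon has weight less than $2\pi$. Cyclic reduction does not increase the weight, by the triangle inequality for $\angle^*$. By our hypotheses, a non-trivial cyclically reduced path has weight at least $2\pi$. Hence the image of the polygon is null-homotopic.

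Now let $W$ be the pullback to $Z\setminus\{v\}$ of the universal cover of $\Gamma$, with the point $v$ added. The polygon lifts to $W$. This space is made of copies of the pieces, glued along single radii in a tree-like pattern, and so it is $\CAT(-\kappa)$.
\end{proof}

\section{Local modification}

In this section we prepare a complex for a new relation. The following objects will be the finite stages of our construction.

\begin{defin}\label{def:adm}
A compact connected length space $K$ is \emph{admissible} if:
\begin{enumerate}[(i)]
\item it is locally $\CAT(-\kappa)$ for some $\kappa>0$;
\item it is a finite regular cell complex of dimension at most $2$, whose edges are geodesic segments, and each of whose closed $2$-cells, with its vertices removed, is a smooth negatively curved Riemannian surface with geodesic boundary;
\item two geodesics issuing from a point at angle $0$ share an initial segment.
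\end{enumerate}
An \emph{admissible pair} $(L,K)$ consists of a compact locally $\CAT(0)$ space $L$ that is a finite regular cell complex of dimension at most $3$, and of an admissible, locally convex subcomplex $K$ with $\pi_1K\to\pi_1L$ an isomorphism.
\end{defin}

Geodesic segments in a $\CAT(0)$ space have connected intersections. So a finite union of geodesic segments in $K$ is a finite graph, and after subdividing we can assume that it lies in the $1$-skeleton. The group $\pi_1K$ is torsion-free and hyperbolic.

A \emph{conformal change by $e^f$} of a length space replaces the length of each path by the integral of $e^f$ along it. We need the following result.

\begin{thm}[Lytchak--Stadler {\cite[Thm~1.1]{LS}}]\label{thm:LS}
If $f$ is a continuous convex function, bounded from below, on a complete $\CAT(0)$ space, then the conformal change by $e^f$ is $\CAT(0)$.
\end{thm}

For a Riemannian manifold and a smooth $f$, the sectional curvatures of a plane $\sigma$ before and after the change satisfy
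\begin{equation}\label{eq:conf}
e^{2f}\sec'(\sigma)=\sec(\sigma)-\tr_\sigma\Hess f+\big|df|_\sigma\big|^2-|df|^2\leq\sec(\sigma)-\tr_\sigma\Hess f.
\end{equation}

\begin{prop}\label{prop:collar}
Let $(L,K)$ be an admissible pair, let $1\neq g\in\pi_1K$, and let $\eps>0$. Let $L^+$ be obtained by gluing $K\times[0,1]$ to $L$ along $K\times\{0\}$, and put $K^+=K\times\{1\}$. There is a length metric on $L^+$ such that:
\begin{enumerate}[(a)]
\item $(L^+,K^+)$ is an admissible pair, and the obvious map $K\to K^+$ is homotopic to a $(1+\eps)$-bi-Lipschitz homeomorphism;
\item on $L\cup(K\times[0,\frac12])$, it differs from the metric of $L$ and the product metric by a continuous conformal factor with values in $[1,1+\eps]$;
\item the closed geodesic representing $g$ in $K^+$ passes through a point $p$ with directions $u_-,u_+$ satisfying $\angle^*(u_-,u_+)>\pi$ in $L^+$.
\end{enumerate}
\end{prop}

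\begin{proof}
\emph{Step 1: bending the collar.} With the product metric on the collar, $L^+$ is locally $\CAT(0)$. In its universal cover, the distance $s$ to the preimage of $K^+$ is a bounded invariant convex function. Make the conformal change by $e^{\mu s^2}$, with $\mu>0$ so small that the factor is at most $1+\eps$. By Theorem~\ref{thm:LS}, the result is locally $\CAT(0)$. The metric on $K^+$ is unchanged. The old nearest-point retraction onto $K^+$ still does not increase lengths, so $K^+$ remains locally convex.

Choose a point $p\in K^+$ on the closed geodesic representing $g$ that is not a vertex. Near $p$, the space $K^+$ consists of a geodesic segment $I$ and finitely many smooth half-discs glued along $I$. (In the interior of a $2$-cell, cut along any geodesic.) Hence near $p$ the space $L^+$ consists of the surface $S$ lying over $I$, and of smooth $3$-manifolds $P_j$ glued along $S$. Each $P_j$ has two totally geodesic faces meeting at right angles, namely $S$ and a half-disc of $K^+$.

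In the product metric, each plane tangent to $P_j$ has negative curvature unless it contains $\partial_s$, in which case it has curvature $0$. By \eqref{eq:conf}, in the new metric $S$ and all the $P_j$ have curvature at most some $-\kappa_1<0$ near $p$.

\emph{Step 2: creating a cone point.} Let $r$ be the distance to $p$. Choose $\rho<\frac14$ so that the above description holds for $r\leq2\rho$, and so that the $1$-skeleton of $K^+$ and the closed geodesic meet this ball only in radii. Fix a smooth non-decreasing function $h\colon(0,\infty)\to\R$ with $h(r)=\log(r/\rho)$ for $r\leq\rho/2$ and $h(r)=0$ for $r\geq\rho$. The required metric is the conformal change by $e^{\eta h(r)}$, for a small $\eta>0$.

To check the curvature bounds, consider first the functions $h_\tau=h(\sqrt{r^2+\tau^2})$ with $0<\tau<\rho/4$, which are smooth on $S$ and on each $P_j$. By Hessian comparison, $\Hess(r^2/2)$ is at least the metric tensor. So where $r^2+\tau^2\leq\rho^2/4$, each plane $\sigma$ satisfies
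$$\tr_\sigma\Hess h_\tau\geq\frac{2}{r^2+\tau^2}-\frac{2r^2}{(r^2+\tau^2)^2}\geq0.$$
Elsewhere, $\Hess h_\tau$ is bounded independently of $\tau$. Since $h_\tau\leq0$, formula \eqref{eq:conf} shows that for small $\eta$ and all $\tau$, the conformal change by $e^{\eta h_\tau}$ has curvature at most $-\kappa_1/2$ on $S$ and on each $P_j$.

The gradient of $r$ is tangent to $I$ and to the faces, so they remain totally geodesic. By Reshetnyak's gluing theorem, $L^+$ remains locally $\CAT(0)$, and $K^+$ remains locally convex and locally $\CAT(-\kappa)$, with $\kappa>0$ independent of $\tau$. As $\tau\to0$, the distance functions on the universal cover converge uniformly on bounded sets. These properties therefore hold for $\tau=0$ as well.

The radii from $p$ remain geodesics. Let $R(r)=\int_0^re^{\eta h}$ be the new distance to $p$. In the coordinate $R$, the new metric is asymptotic at $p$ to the Euclidean cone over the old link, with its length metric multiplied by $1+\eta$. So $\angle^*$ at $p$ is multiplied by $1+\eta$. It follows that the closed geodesic remains locally geodesic and satisfies (c), and that Definition~\ref{def:adm}(iii) still holds. After making $p$ a vertex, the pair is admissible.

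Finally, as $\eta\to0$, we have $R(r)/(re^{\eta h(r)})\to1$ and $R(r)\to r$ uniformly on $(0,\rho]$. Hence the radial homeomorphism $r\mapsto\rho R(r)/R(\rho)$, from the new ball to the old one, has bi-Lipschitz constant tending to $1$. This gives (a). Step 2 does not affect $L\cup(K\times[0,\frac12])$, which gives (b).
\end{proof}

We now choose the relator. Let $H$ be a non-cyclic subgroup of $\pi_1K$, and let $x\in\pi_1K$. Apply Proposition~\ref{prop:collar} to some $1\neq g\in H$, and identify $\pi_1K$ with $\pi_1(K^+,p)$ using a lift $\tilde p$ of $p$ on the axis of $g$. A \emph{turn} is an unordered pair of directions at a point.

\begin{lem}\label{lem:loops}
There are $\delta_0>0$ and non-trivial geodesic loops $a,b,c$ in $K^+$ based at $p$ such that:
\begin{enumerate}[(a)]
\item $a$ and $b$ represent non-commuting elements of $H$, and $c$ represents an element of $HxH$;
\item for all $e,e'\in\{a,b,c\}$, the turn between $e$ and $e'$ in the concatenation $ee'$ satisfies $\angle^*\geq\pi+\delta_0$ in $L^+$.
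\end{enumerate}
\end{lem}

\begin{proof}
Let $g^{\pm\infty}$ be the endpoints of the axis of $g$, and let $u_\pm$ be the corresponding directions at $\tilde p$. Choose $\delta_0>0$ with $\angle^*(u_-,u_+)\geq\pi+3\delta_0$. No element $y$ sends $g^{+\infty}$ to $g^{-\infty}$. Indeed, $g$ and $ygy^{-1}$ would then have the same axis, so $y$ would reverse it and fix a point.

Consequently, for each $y$ and $M\to\infty$, the points $(g^Myg^M)^{\pm1}\tilde p$ converge to $g^{\pm\infty}$, and the directions from $\tilde p$ to these points converge to $u_\pm$. The stabiliser of the axis is cyclic, so some $h\in H$ does not preserve the axis. For $M$ large, the loops representing $g^{2M}$, $g^Mhg^M$, and $g^Mxg^M$ have the required properties.
\end{proof}

Let $\Theta\subset K^+$ be the union of $a,b,c$, subdivided so that it is a simplicial graph and a subcomplex. By (b), each positive word in $a,b,c$ is a closed geodesic, and in particular a cyclically reduced edge-path in $\Theta$.

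\begin{lem}\label{lem:word}
For all large $N$ there is a closed path $w=cW_1\cdots W_m$, with $m=N^9$ and $W_i\in\{ab,ba\}$, such that each oriented path of $N$ edges occurs at most once in total in the cyclic paths $w$ and $w^{-1}$.
\end{lem}

\begin{proof}
The paths $ab$ and $ba$ are distinct and have the same number $q$ of edges. Let $q'$ be the number of edges of $c$. Suppose that a path of $N$ edges occurs twice. Discard the edges that lie in $c$ in either occurrence. We are left with a path of $n=\lfloor(N-2q')/3\rfloor$ edges that occurs twice, possibly with opposite orientations, in $W_1\cdots W_m$. If the orientations are opposite, then the occurrences share no edge, since a non-trivial reduced path differs from its inverse.

In both cases, once the positions and the relative orientation are fixed, each edge of the later occurrence is determined by an earlier edge. Thus at least $n/q-2$ of the blocks $W_i$ are determined by the preceding blocks. The number of words failing the conclusion is therefore at most $2(qm)^22^{m-n/q+2}$, which is less than $2^m$ for large $N$.
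\end{proof}

\section{Adding a relation}

The following is the inductive step. Its last part says that, at a prescribed scale, the new complex has almost the same geometry as the old one.

\begin{prop}\label{prop:step}
Let $(L,K)$ be an admissible pair, let $H$ be a non-cyclic subgroup of $\pi_1K$, let $x\in\pi_1K$, and let $\eps>0$. There is an admissible pair $(L',K')$ with the following properties.
\begin{enumerate}[(1)]
\item The complex $L'$ is obtained from $L\cup(K\times[0,1])$ by attaching a finite $2$-complex along a subgraph of $K\times\{1\}$. Its metric on $L\cup(K\times[0,\frac12])$ is as in Proposition~\ref{prop:collar}(b).
\item The induced map $\pi_1K\to\pi_1K'$ is surjective, and sends $x$ into the image of $H$.
\item This map is induced by an embedding $j\colon K\to K'$. There are a set $U$ containing the $\frac1\eps$-neighbourhood of $j(K)$, and maps $\Pi\colon U\to K$ and $t\colon U\to[0,\infty)$, such that:
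\begin{itemize}
\item $j$ and $(\Pi,t)\colon U\to K\times\R$ multiply lengths of paths by at most $1+\eps$;
\item $\Pi\circ j=\mathrm{id}$ and $t\circ j=0$;
\item $j\circ\Pi$ is homotopic to $\mathrm{id}_U$ relative to $j(K)$, with the track of each $z$ of length at most $2t(z)$;
\item each homotopically non-trivial loop in $K'$ meets $\{t\leq\eps\}$.
\end{itemize}
\end{enumerate}
\end{prop}

The proof occupies this section. We keep $L^+,K^+,\Theta,\delta_0$ from the previous section, constructed with a constant much smaller than $\eps$. Let $\ell_0$ be the length of the shortest edge of $\Theta$, and let $\ell_1$ be the length of the longest of $a,b,c$. Let $\omega$ be the least angle between two distinct edges of $\Theta$ at a common vertex. By Definition~\ref{def:adm}(iii), we have $\omega>0$. Implicit constants below may depend on these data and on $\eps$, but not on $N$. For $N$ large, take $w$ from Lemma~\ref{lem:word}, and put
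$$\theta=N^{-2},\qquad\delta=N^{-8}.$$

Call a turn in $\Theta$ \emph{wide} if it satisfies $\angle^*\geq\pi+\delta_0$ in $L^+$. Cutting $w$ at all of its wide turns divides it into at least $N^9$ \emph{sides}, with lengths in $[\ell_0,\ell_1]$.

\begin{lem}\label{lem:disc}
For $N$ large and all sufficiently small $\kappa'>0$, there is a disc $D$ made of polygons of curvature $-\kappa'$, with the following properties. Its boundary consists of geodesic segments with the lengths of the sides of $w$, meeting at corners of angle $\pi-\delta$. Its interior cone points have angle greater than $2\pi$, and lie at distance at least $\ell_0/(3\delta)$ from $\partial D$.
\end{lem}

\begin{proof}
We first use Euclidean polygons. On each side erect a trapezoid with base angles $(\pi-\delta)/2$ and legs of length $\ell_0/(2\delta)$. Its top has length in $[\ell_0/2,\ell_1]$. On the top erect an isosceles triangle with legs of length $2\ell_1/\delta$. The apex angle is at least $\ell_0\delta/(4\ell_1)$ and less than $\delta$, so the base angles exceed $(\pi-\delta)/2$.

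Glue these figures cyclically along the legs. The total angle at a top vertex of a trapezoid exceeds $(\pi+\delta)+(\pi-\delta)$. The total angle at the centre is at least $N^9\ell_0\delta/(4\ell_1)$, which exceeds $2\pi$ for large $N$. These strict inequalities persist if we repeat the construction in curvature $-\kappa'$, with the same side lengths, leg lengths, and base angles of the trapezoids.
\end{proof}

We always choose $\kappa'$ after $N$, so small that $K^+$ is locally $\CAT(-\kappa')$ and that the Euclidean estimates below remain valid.

Attaching $D$ along $w$ would create positive curvature wherever two corners lie over the same turn. We therefore fold $D$ near its boundary. Let $x_i$ be the points of $\partial D$ corresponding to the consecutive vertices of $w$, indexed cyclically. From $x_i$ draw two geodesics into $D$: the geodesic $\lambda_i$ at angle $\theta$ to the edge $x_ix_{i+1}$, and the geodesic $\rho_i$ at angle $\theta$ to the edge $x_ix_{i-1}$.

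Along $O(N)$ consecutive edges, $\partial D$ turns by $O(N\delta)$, which is much smaller than $\theta$. So for $0<k-i\leq N+1$, the geodesics $\lambda_i$ and $\rho_k$ meet at a point $z_{ik}$, and the triangle $x_iz_{ik}x_k$ has base angles $\theta+O(N\delta)$. If $\ell$ is the length of the boundary path from $x_i$ to $x_k$, then both legs of this triangle have length
$$\frac{\ell}{2\cos\theta}+O(N^2\delta/\theta)=\frac{\ell}{2\cos\theta}+O(N^{-4}).$$
Hence the points $z_{ik}$ appear on each $\lambda_i$ and each $\rho_k$ in the order of increasing $k-i$. Moreover, $\lambda_{i+1}$ starts at distance at least $\ell_0\sin\theta$ from $\lambda_i$, and their directions differ by at most $\delta$. So they do not meet within distance $O(N)$, and the same holds for $\rho_k$ and $\rho_{k-1}$.

Put $z_{ii}=x_i$. The two families thus cut a neighbourhood of $\partial D$, which we call the \emph{band}, into convex cells $Q_{ik}$ with $0<k-i\leq N+1$. The cell $Q_{i,i+1}$ is the triangle $x_iz_{i,i+1}x_{i+1}$. For $k-i\geq2$, the cell $Q_{ik}$ is the quadrilateral with consecutive vertices
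$$z_{ik},\quad z_{i,k-1},\quad z_{i+1,k-1},\quad z_{i+1,k}.$$
The band lies within distance $O(N\theta)=O(1/N)$ of $\partial D$.

Label $z_{ik}$ and $Q_{ik}$ by the path $J$ in $\Theta$ that $w$ traverses from $x_i$ to $x_k$. The path $J$ determines its edge lengths and which of its turns are wide. It therefore determines the shape of $Q_{ik}$, and indeed of the whole region $\Delta_{ik}$ bounded by the boundary path, $\lambda_i$, and $\rho_k$. Reversing $J$ exchanges the two families of geodesics.

\begin{defin}
Let $E$ be the quotient of $D$ obtained by identifying any two cells whose labels are equal or inverse to each other, by the isometry matching their labelled vertices, and by mapping $\partial D$ onto $\Theta$ along $w$. Put
$$K'=K^+\cup_\Theta E,\qquad L'=L^+\cup_\Theta E.$$
\end{defin}

For each non-trivial subpath $J$ of $w$ with at most $N+1$ edges, taken up to reversal, the folded band has exactly one cell $Q_J$ and one vertex $z_J$. It also has two edges leading from $z_J$ to the vertices obtained by deleting the first or the last edge of $J$. By Lemma~\ref{lem:word}, there are no identifications on the inner boundary of the band, whose vertices have labels with $N$ or $N+1$ edges.

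\begin{lem}\label{lem:curv}
For $N$ large, $(L',K')$ is an admissible pair, and $\pi_1K'$ is the quotient of $\pi_1K$ by the normal closure of $w$.
\end{lem}

\begin{proof}
We check that $K'$ is locally $\CAT(-\kappa')$ and that $L'$ is locally $\CAT(0)$. At interior points of edges of the folded band, including those of $\Theta$, this follows from Reshetnyak's gluing theorem. At points of $E$ near which nothing is identified, it follows from Lemma~\ref{lem:disc}. Two kinds of vertices remain.

\emph{Vertices $z_J$, where $J$ has between $1$ and $N-1$ edges.} In $D$, the two geodesics through a preimage of $z_J$ form four sectors with angles $\pi-\varphi,\varphi,\pi-\varphi,\varphi$. Here $\varphi=2\theta+O(N\delta)<\pi/2$ depends only on $J$.

The link of $z_J$ in $E$ is a bipartite graph without multiple edges. One class consists of a vertex $d$, corresponding to deleting the first edge of $J$, and one vertex for each edge that precedes $J$ in $w^{\pm1}$. The other class consists of a vertex $d'$, corresponding to deleting the last edge, and one vertex for each edge that follows $J$. An edge of the link has length $\varphi$ if exactly one of its endpoints lies in $\{d,d'\}$, and length $\pi-\varphi$ otherwise.

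An embedded cycle has at most four edges of length $\varphi$. A cycle with four edges has at most two of them, since if it contains both $d$ and $d'$, then it contains the edge $dd'$. So each embedded cycle has at least four edges, at least two of which have length $\pi-\varphi$. Its length is at least $2\pi$, as required.

\emph{Vertices $v$ of $\Theta$.} Let $\Lambda$ be the link of $v$ in $E$, and let $V$ be the set of directions of $\Theta$ at $v$. Each $u\in V$ has valence one in $\Lambda$, and is joined to a vertex $\hat u$ by an edge of length $\theta$. Each turn $\{u,u'\}$ taken by $w$ gives exactly one further edge $\hat u\hat u'$, which we call \emph{long}. Its length is $\pi-2\theta-\delta$ if the turn is wide, and $\pi-2\theta$ otherwise.

We apply Lemma~\ref{lem:glue}, with $B$ a small ball about $v$ in $L^+$ or in $K^+$. An embedded cycle in $\Lambda$ has at least three long edges, so its length exceeds $2\pi$. Consider paths $P_1,\ldots,P_k$ as in $(*)$. Each contains a long edge, so it has length at least $\pi-\delta$. If together they traverse at least two long edges, then the sum in $(*)$ is at least
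$$2\pi-2\theta-2\delta+\omega,$$
which exceeds $2\pi$ for large $N$. Otherwise $k=1$, and the endpoints of $P_1$ form a turn of $w$. If this turn is wide, then the sum is at least $(\pi-\delta)+(\pi+\delta_0)\geq2\pi$. If it is not, then the sum is at least $\pi+\pi$, since $w$ is a geodesic. This proves $(*)$ and the curvature bounds.

The nearest-point retraction $L^+\to K^+$ extends by the identity to a retraction $L'\to K'$ that does not increase lengths. Hence $K'$ is locally convex in $L'$. After subdividing $E$, condition (ii) of Definition~\ref{def:adm} is clear. Condition (iii) needs checking only at the vertices $v$ of $\Theta$. There the geodesics from $v$ are radii of $B$ or of the cone over $\Lambda$. The logarithm maps combine to a $1$-Lipschitz map to the Euclidean cone over the space of directions of $B$ with $\Lambda$ attached. Distinct germs of radii go to distinct rays, so they make a positive angle.

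Finally, collapsing the cells $Q_J$ in the order of decreasing number of edges of $J$ deforms the folded band onto $\Theta$. The rest of $E$ is an open disc, attached along a loop homotopic to $w$. This computes both $\pi_1K'$ and $\pi_1L'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Property (1) holds by construction. Since $w$ represents an element of $HxH$, property (2) follows from Lemma~\ref{lem:curv}. By Proposition~\ref{prop:collar}(a), it suffices to prove (3) for the inclusion $K^+\subset K'$, with the factor $1+\eps$ replaced by one tending to $1$ as $N\to\infty$.

On each trapezoid of $D$, let $t$ be the distance to the base. This is continuous across the legs. Let $D_0$ be the set where $t\leq1/\eps$, and let $U$ be the union of $K^+$ and the image of $D_0$.

In a trapezoid, the level set at height $t$ projects orthogonally onto the base, except for an interval of length $\gamma(t)=O(\delta t)$ at each end. Put $\beta(t)=\min\{t,\ell_0/3\}$. Near each end of the base, in terms of the distance to that end, follow the projection by the affine stretch of $[\gamma(t),\beta(t)]$ onto $[0,\beta(t)]$. This defines a continuous map $\Pi_0\colon D_0\to\partial D$. The stretch changes derivatives by $O(\delta)$. Hence
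$$(\Pi_0,t)\colon D_0\to\partial D\times[0,1/\eps]$$
is a homeomorphism whose bi-Lipschitz constant, for the length metrics, tends to $1$.

Let $z\in\Delta_{ik}$, and let $J$ be the label of $z_{ik}$. Since the base angles of $\Delta_{ik}$ equal $\theta$, the orthogonal projection of $z$ lies on the boundary path from $x_i$ to $x_k$, at distance at least $t(z)$ from its ends. So only the corners in the interior of that path influence $\Pi_0(z)$. Moreover, the fibre of $\Pi_0$ from $z$ to $\partial D$ stays in $\Delta_{ik}$. Thus $t(z)$, the position of $\Pi_0(z)$ on $J$, and this part of the fibre are all determined by $J$ and the position of $z$ in $\Delta_{ik}$.

They are therefore compatible with the identifications defining $E$. Extending by the identity on $K^+$, we obtain $\Pi$, $t$, and the required homotopy. For large $N$ we have $t\leq\eps$ on the band. The complement in $K'$ of $K^+$ and the folded band is an open disc, which gives the last assertion of (3).
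\end{proof}

\section{Application: Tarski monsters}

Before iterating Proposition~\ref{prop:step}, we show that it hardly moves the axis of a given element. We write $\tilde j\colon\widetilde K\to\widetilde K'$ for the equivariant lift of $j$ to the universal covers.

\begin{lem}\label{lem:axis}
Let $K$ be admissible, let $1\neq g\in\pi_1K$, let $y$ be a point on the axis $A$ of $g$, and let $\eta>0$. If $\eps$ is small enough, then for each $K'$ as in Proposition~\ref{prop:step}, the image $g'$ of $g$ is non-trivial, and its axis $A'$ passes within $\eta$ of $\tilde jy$.
\end{lem}

\begin{proof}
Let $\tau$ be the translation length of $g$. A null-homotopic loop of length $\ell$ in $K'$ contracts within its $\ell$-neighbourhood, since $\widetilde K'$ is $\CAT(0)$. So if $g'$ were trivial and $\eps$ small, then the image of the closed geodesic representing $g$ would contract in $U$. Applying $\Pi$ would give $g=1$.

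Suppose that the second assertion fails for a sequence of complexes $K'$ with $\eps\to0$. Let $z$ be the point at distance $\eta$ from $\tilde jy$ on the shortest geodesic to $A'$. The displacement function of $g'$ is convex and minimal on $A'$, so $d(z,g'z)\leq(1+\eps)\tau$.

The ball of radius $1/\eps$ about $\tilde jy$ is convex and lies over $U$. So on this ball $(\Pi,t)$ lifts to a $(1+\eps)$-Lipschitz map $(\widetilde\Pi,t)$ to $\widetilde K\times\R$ with $\widetilde\Pi(\tilde jy)=y$. For small $\eps$ we have $\widetilde\Pi(g'z)=g\widetilde\Pi(z)$. On the segment from $z$ to $g'z$, the function $t$ starts and ends with the value $t(z)$, and is somewhere at most $\eps$. Hence
$$d\big(\widetilde\Pi z,g\widetilde\Pi z\big)^2+4\max\{t(z)-\eps,0\}^2\leq(1+\eps)^4\tau^2.$$
The first term is at least $\tau^2$. So $t(z)\to0$, and along a subsequence $\widetilde\Pi z$ converges to a point $y'\in A$. The bound on the tracks in Proposition~\ref{prop:step}(3) gives $d(z,\tilde jy')\to0$.

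Consider on $A$ the functions $F(q)=d(\tilde jq,A')-d(\tilde jy,A')$. They are $\tau$-periodic and $(1+\eps)$-Lipschitz, and vanish at $y$, so a subsequence converges uniformly. On each bounded interval of $A$, the map $\tilde j$ is eventually $(1+\eps)$-bi-Lipschitz, with left inverse $\widetilde\Pi$. By the $\CAT(0)$ inequality, its distance from the geodesic with the same endpoints tends to $0$. Since the distance to $A'$ is convex, the limit of the functions $F$ is convex. Being periodic, it vanishes. This contradicts $F(y')\to-\eta$.
\end{proof}

Theorems~\ref{thm:A} and~\ref{thm:B} follow from the next result, applied for instance to a wedge of two circles.

\begin{thm}\label{thm:general}
Let $K_0$ be a finite connected piecewise hyperbolic complex of dimension at most $2$ that is locally $\CAT(-1)$. If $\pi_1K_0$ is not cyclic, then it has a quotient $G$ satisfying the conclusions of Theorems~\ref{thm:A} and~\ref{thm:B}.
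\end{thm}

\begin{proof}
\emph{Step 1: the sequence.} After subdividing, $(L_0,K_0)$ with $L_0=K_0$ is an admissible pair. Enumerate the triples $(u_i,v_i,x_i)$, for $i\geq0$, of elements of $G_0=\pi_1K_0$. Enumerate also the elements $g_0,g_1,\ldots$ of $G_0$, with $g_0$ a non-trivial commutator. We use the same letters for images in quotients.

Suppose that we have constructed $(L_i,K_i)$, with $g_0\neq1$ in $G_i=\pi_1K_i$. Let $H=\langle u_i,v_i\rangle\leq G_i$ if this subgroup is not cyclic, and let $H=G_i$ otherwise. Apply Proposition~\ref{prop:step} to $H$, $x_i$, and some $\eps_i\leq2^{-i-2}$, to obtain $(L_{i+1},K_{i+1})$. Note that $\prod(1+\eps_i)<2$.

Choose basepoints $o_i\in\widetilde K_i$ compatible with the maps $\tilde j$. We take $\eps_i$ so small that Lemma~\ref{lem:axis} applies, with $\eta=2^{-i}$, to each of $g_0,\ldots,g_i$ that is non-trivial in $G_i$, and to the point of its axis nearest to $o_i$.

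Let $G$ be the direct limit of the groups $G_i$. It is finitely generated and torsion-free, and it is not abelian since $g_0\neq1$ in $G$. We record three properties.

First, if $g\in G_0$ is non-trivial in $G$, then its axes in the spaces $\widetilde K_i$ stay at bounded distance from $o_i$. Indeed, for large $i$ these distances satisfy $r_{i+1}\leq(1+\eps_i)r_i+2^{-i}$.

Second, there is $s>0$ such that each homotopically non-trivial loop in each $K_i$ has length at least $s$. Indeed, such a loop in $K_{i+1}$ of length at most $1$ comes within $2\eps_i$ of $j(K_i)$, so it lies in $U$. Its image under $\Pi$ is non-trivial, and longer by a factor of at most $1+\eps_i$.

Third, for each $R$ there is a finite subset of $G$ containing the image of each $g\in G_i$ with $d(o_i,go_i)\leq R$, for all large $i$. To see this, fix $k$ with $2^k\geq R$. A based loop of length at most $R$ in $K_i$, with $i>k$, can be pushed by the maps $\Pi$ successively to $K_{i-1},\ldots,K_k$. Its length stays below $2R$, and its image in $G$ does not change. Only finitely many elements of $G_k$ move $o_k$ by at most $2R$.

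From now on we rescale all the metrics by the same factor, so that $s=1$.

\emph{Step 2: the space $X$.} An ultralimit of the pointed spaces $(\widetilde K_i,o_i)$ is a complete $\CAT(0)$ space. It has dimension at most $2$, since an upper bound on the geometric dimension passes to ultralimits \cite[Lem~11.1]{Lyt}, \cite[Prop~6]{IK}. For $g\in G_0$ we have $d(o_i,go_i)\leq2d(o_0,go_0)$. So $G_0$ acts on the ultralimit, and this action factors through $G$.

By the third property, the action of $G$ is proper. By the second, each non-trivial element moves each point by at least $1$. By the first, its axes converge to an axis, so it is hyperbolic. Let $X$ be the closed convex hull of the orbit of the basepoint. It is separable. Since projection to $X$ does not increase displacements, the non-trivial elements are hyperbolic on $X$ as well.

\emph{Step 3: the group.} If $u,v\in G$ generate a non-cyclic subgroup, then so do their lifts in each $G_i$. By Proposition~\ref{prop:step}(2) and our enumeration, each $x\in G$ then lies in $\langle u,v\rangle$. So each proper subgroup of $G$ is locally cyclic, and hence embeds in $\mathbb Q$. On such a subgroup, translation length in $X$ is a constant multiple of the absolute value. Since non-trivial elements have translation length at least $1$, the subgroup is cyclic.

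Suppose that $\langle z\rangle$ is a non-trivial normal subgroup of $G$. Then each of finitely many generators conjugates $z$ to $z^{\pm1}$, and these relations already hold in some $G_i$. But a torsion-free hyperbolic group with an infinite cyclic normal subgroup is cyclic. Hence $G$ is simple, and it is a Tarski monster.

Note that $G$ cannot act freely on an $\R$-tree. Having no non-abelian free subgroup, it would fix an end or preserve a line, and a group acting freely in this way is abelian. In particular, $X$ has dimension exactly $2$.

\emph{Step 4: the boundary of $X$.} We use the splitting argument of \cite[\S2.1]{HIJKW}. Suppose that $G$ fixes the endpoint of a geodesic ray $c$. Then $G$ acts on an ultralimit of the spaces $(X,c(n))$, and non-trivial elements still move all points by at least $1$. The ray gives a line in this ultralimit that is parallel to all of its translates. So $G$ preserves its parallel set $T\times\R$. Here $T$ has dimension at most $1$, so it is an $\R$-tree. Since $G$ is perfect, it acts trivially on the factor $\R$, and thus freely on $T$, a contradiction.

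By \cite[Thm~1.6]{CL}, an amenable group acting on a complete finite-dimensional $\CAT(0)$ space fixes a point at infinity or preserves a flat. A group acting properly on a flat is virtually abelian. So $G$ is not amenable, which completes the proof of Theorem~\ref{thm:B}.

\emph{Step 5: the space $Y$.} Let $L_\infty=\bigcup L_i$, so that $\pi_1L_\infty=G$. By Proposition~\ref{prop:step}(1), the set $O_i=L_i\cup(K_i\times[0,\frac12))$ is open in all later $L_k$, and its cells are subdivided only finitely many times. So $L_\infty$ is a locally finite regular cell complex of dimension $3$, and its barycentric subdivision is simplicial.

On $O_i$, each step $k>i$ changes the metric by a continuous conformal factor in $[1,1+\eps_k]$. The products of these factors converge uniformly, and define a length metric on $L_\infty$ inducing its topology. A path from $L_0$ that leaves $O_i$ crosses $i+1$ disjoint collars of width at least $\frac12$ (before rescaling). Hence $L_\infty$ is proper.

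Let $q\in L_\infty$, and fix a contractible neighbourhood of $q$ in some $O_i$. The metrics $d_k$ of the spaces $L_k$, for $k>i$, are uniformly bi-Lipschitz to each other near $q$. So there is $r>0$, independent of $k$, such that the $d_k$-ball of radius $10r$ about $q$ lies in that neighbourhood. The $d_k$-ball of radius $r$ then lifts isometrically to $\widetilde L_k$, and so it is $\CAT(0)$. Since the metrics $d_k$ converge uniformly near $q$, the four-point condition holds near $q$ in $L_\infty$. Thus $L_\infty$ is locally $\CAT(0)$, and its universal cover $Y$ is a proper $\CAT(0)$ space on which $G$ acts freely and properly.

Finally, a homotopically non-trivial loop in $L_\infty$ lies in some $L_i$. Its length in $L_\infty$ is at least its length in $L_i$. The latter is at least the length of its nearest-point projection to $K_i$, and so at least $1$. This completes the proof of Theorem~\ref{thm:A}.
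\end{proof}

\end{document}
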